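\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,multicol}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{main*}{Main Result}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Sk}{\operatorname{Sk}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[LMOV integrality for all reductive groups]{LMOV integrality for all reductive groups\\ and the orthogonal LMOV conjecture}
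\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the Labastida--Mari\~no--Ooguri--Vafa (LMOV) integrality of quantum link invariants from the general linear groups to every connected reductive group and every representation, for links in the three-sphere and in the solid torus. This includes the spin representations and the exceptional groups. For the orthogonal series we also prove the two-variable statement conjectured by L.~Chen and Q.~Chen. Both proofs compute the leading effect of a crossing change near a root of unity. The second rests on congruence skein relations, which we establish in the Kauffman skein module of an arbitrary oriented three-manifold.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

In 1999, Ooguri and Vafa \cite{OV} predicted from string duality that the coloured HOMFLY-PT polynomials of a knot are governed by a table of integers. Labastida, Mari\~no and Vafa \cite{LMV} sharpened the prediction and extended it to links. The resulting LMOV conjecture was established by Liu and Peng \cite{LP}, and recently for all framings by Liu, Peng and Zhu \cite{LPZ}. These results concern the general linear groups.

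Our subject is the {\em integrality problem} for the other groups. Write $\{k\}=q^k-q^{-k}$ and $z=\{1\}$. Let $L$ be a framed link whose $n$ components carry representations $V_1,\dots,V_n$ of a group $G$, and let $J$ be the quantum invariant associated with $G$. With one alphabet $x^\alpha$ for each component, the {\em partition function} is
\begin{equation}\label{eq:Z}Z=\sum_{\lambda^1,\dots,\lambda^n}J\big(L;s_{\lambda^1}(V_1),\dots,s_{\lambda^n}(V_n)\big)\,s_{\lambda^1}(x^1)\cdots s_{\lambda^n}(x^n),
\end{equation}
where $s_\lambda$ denotes both the Schur function and the Schur functor. Let $\Psi_e$ raise every variable to the $e$-th power, and define $f$ by
\[
\log Z=\sum_{e\geq1}\frac1e\,\Psi_ef .
\]
Let $\hat f$ be the result of replacing each power sum $p_k(x^\alpha)$ in $f$ by $p_k(x^\alpha)/\{k\}$. On its face, $\hat f$ has poles of unbounded order at all roots of unity. The problem is to show that almost all of them cancel. For the HOMFLY-PT invariant, where the rank is replaced by a second variable $t$, the LMOV theorem says that the Schur coefficients of $z^2\hat f$ lie in $\Z[z^2,t^{\pm1}]$. We prove the following.

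\begin{main*}
\leavevmode
\begin{enumerate}
\item Let $G$ be any connected complex reductive group, with representation ring $R(G)$. For every link in the solid torus with even framings, and for all representations $V_1,\dots,V_n$, the Schur coefficients of $z\hat f$ lie in $R(G)[q^{\pm1}]$. For links in $S^3$ they lie in $\Z[q^{\pm1}]$.
\item The orthogonal LMOV conjecture \cite[Conjecture 1.1]{CC} for the two-variable coloured Kauffman polynomials holds for every link in $S^3$, in every framing.
\end{enumerate}
\end{main*}

The coefficients of $\log Z$ are {\em cumulants} of links whose components are coloured by Adams operations $\psi^kV$. When $q^{2k}=1$ such a component is {\em transparent}: other strands pass through it freely. Each crossing change with it therefore contributes a zero. This removes a pole of $\hat f$ unless all components are transparent at once. In that case we compute the leading terms and match them with the multiple cover terms $\Psi_ef$.

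For a fixed group only one leading term is needed, and we show that it is computed by the maximal torus. When $t$ is a free variable two terms are needed, and they depend on the knotting of the components. We control them by two congruence skein relations (Theorem~\ref{thm:congruence}), one for a crossing of two components and one for a self-crossing. The second is deduced from the first using the Casimir element of the Hecke algebra. The deduction also explains why unoriented contributions have only odd multiple covers.

\subsection*{Motivation: BPS counts}
For the classical groups, the integers in question are expected to count BPS states of a topological string which is dual to Chern--Simons theory at large rank \cite{OV,LMV,BFM,Ma}. That reasoning does not reach an exceptional group, which has no large rank limit, or a spin representation, which is not a tensor. Part (1) shows that the integrality does not depend on such a limit. We do not give a geometric interpretation of the resulting integers.

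\subsection*{Related work}
Chen and Chen \cite{CC} formulated the orthogonal conjecture in collaboration with Reshetikhin. They proved the required estimate at $q=1$ and verified special cases, including some torus links. Following \cite{BFM}, Mari\~no \cite{Ma} proposed a finer conjecture for the Kauffman polynomials of links in $S^3$. It predicts the same divisibility, together with congruences modulo $2$ involving composite HOMFLY-PT invariants, which we do not address. We know of no earlier version of part (1) for spin representations or exceptional groups.

Congruence skein relations for the HOMFLY-PT polynomial were conjectured by Chen, Liu, Peng and Zhu \cite{CLPZ}. The plan of deriving integrality from such relations belongs to these authors and to \cite{LP,LPZ}. Our main input in the orthogonal case is a commutation relation of Morton, Pokorny and Samuelson \cite{MPS,Po}. Transparency of power sums at roots of unity is familiar from \cite{BW,BH}; see also \cite{KM}. Expanding a change of layering into single crossing changes is the device by which the Goldman bracket and the Turaev cobracket are extracted from skein modules in \cite{Tu,BDHLS}.

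\subsection*{Organisation}
Section~\ref{sec:concept} reduces integrality to two local statements about cumulants. Section~\ref{sec:prelim} collects the facts we quote. Part (1) of the main result is Theorem~\ref{thm:reductive}, proved in Section~\ref{sec:reductive}. Part (2) is Theorem~\ref{thm:orthogonal}, proved in Section~\ref{sec:orthogonal}.

\section{Conceptual summary}\label{sec:concept}

Let $\bA$ be the annulus. We regard links in $S^3$ as links in a ball inside $\bA\times I$. Let $J$ be an invariant of coloured framed links in $\bA\times I$ with values in a commutative ring. Assume that $J(\emptyset)=1$, and that $J(L\cup L')=J(L)J(L')$ whenever $L$ lies above $L'$.

\begin{definition}
Suppose that the components of a link are distributed into {\em groups} $L_1,\dots,L_l$. Their {\em cumulant} is
\[
\kappa(L_1,\dots,L_l)=\sum_{\Pi}(-1)^{|\Pi|-1}(|\Pi|-1)!\prod_{B\in\Pi}J\Big(\bigcup_{i\in B}L_i\Big),
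\]
where $\Pi$ runs over the set partitions of $\{1,\dots,l\}$. We extend $\kappa$ multilinearly to groups which are linear combinations of links.
\end{definition}

\begin{lem}\label{lem:lift}
Let $l\geq2$.
\begin{enumerate}
\item If $L_1$ lies above all other groups, then the cumulant is zero.
\item If $L^+$ and $L^-$ differ by a crossing change between groups $1$ and $j$, then $\kappa(L^+)-\kappa(L^-)$ is a cumulant of $l-1$ groups. Its first group is $L_1^+\cup L_j^+-L_1^-\cup L_j^-$, and the remaining groups are unchanged.
\end{enumerate}
\end{lem}

\begin{proof}
Take variables with $u_i^2=0$. The cumulant is the coefficient of $u_1\cdots u_l$ in the logarithm of $\sum_BJ(\bigcup_{i\in B}L_i)\prod_{i\in B}u_i$. In (1) this sum is the product of $1+J(L_1)u_1$ and a factor without $u_1$. In (2), the partitions which separate $1$ from $j$ contribute equally to both cumulants. The others are the partitions of the set in which $1$ and $j$ are identified.
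\end{proof}

Thus, by changing crossings one at a time until $L_1$ lies on top, we write a cumulant as a signed sum of cumulants with one group fewer. We call this {\em lifting the first group}.

Let $\nu=(\nu^1,\dots,\nu^n)$ be a tuple of partitions, and list all its parts as $\bk=(k_1,\dots,k_l)$. Put $p_\nu=\prod_\alpha p_{\nu^\alpha}(x^\alpha)$, and let $\fz_\nu$ be the product of the centraliser orders of permutations of cycle types $\nu^1,\dots,\nu^n$. For each part $k$ of $\nu^\alpha$, take a parallel copy of component $\alpha$ and colour it by $\psi^kV_\alpha$. Let $\kappa_\bk$ be the cumulant of these $l$ components.

By the Cauchy identity, $Z$ is the invariant of $L$ with colours $\exp\big(\sum_k\psi^kV_\alpha\cdot p_k(x^\alpha)/k\big)$. Products of colours correspond to parallel copies, so the exponential formula gives $\log Z=\sum_\nu\kappa_\bk\,p_\nu/\fz_\nu$. M\"obius inversion and the identity $\fz_\nu=e^l\fz_{\nu/e}$ now give
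\begin{equation}\label{eq:fhat}
\hat f=\sum_\nu\frac{B_\bk}{\{k_1\}\cdots\{k_l\}}\,\frac{p_\nu}{\fz_\nu},
\qquad
B_\bk=\sum_{e\mid\bk}\mu(e)\,e^{l-1}\,\Psi_e\kappa_{\bk/e}.
\end{equation}

To study a root of unity $\zeta$, we always use the notation
\[
q=\zeta\exp(h),\qquad d=\text{the order of }\zeta^2,\qquad r=\#\{i: d\mid k_i\}.
\]
The denominator in \eqref{eq:fhat} vanishes to order exactly $r$ in $h$. The next lemma gives a criterion for the numerator to do the same.

\begin{lem}\label{lem:criterion}
Let $\chi$ be either the constant function $1$ or the indicator function of the odd integers. Suppose that a family of rational functions $\kappa_\bk$ satisfies, at every $\zeta$ with $d>1$,
\begin{enumerate}
\item[(a)] $\kappa_\bk\equiv0\pmod{h^r}$ if $r<l$;
\item[(b)] $\kappa_\bk\equiv\chi(d)\,d^{l-1}\Psi_d\kappa_{\bk/d}\pmod{h^l}$ if $r=l$.
\end{enumerate}
Then $\sum_{e\mid\bk}\mu(e)\chi(e)e^{l-1}\Psi_e\kappa_{\bk/e}\equiv0\pmod{h^r}$ at every such $\zeta$.
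\end{lem}

\begin{proof}
The number $r$ is the same for the pair $(\zeta^e,\bk/e)$ as for $(\zeta,\bk)$. If $r<l$, then $\zeta^{2e}\neq1$, and (a) at $\zeta^e$ applies to each term.

Let $r=l$ and put $m=\operatorname{lcm}(d,e)$, so that $\zeta^{2e}$ has order $m/e$. By (b) at $\zeta^e$, or trivially if $m=e$,
\[
\chi(e)e^{l-1}\Psi_e\kappa_{\bk/e}\equiv\chi(m)m^{l-1}\Psi_m\kappa_{\bk/m}\pmod{h^l}.
\]
Choose a prime $p\mid d$. For $p\nmid e$, the divisors $e$ and $pe$ give the same $m$ and opposite values of $\mu$. Hence the terms cancel in pairs.
\end{proof}

\begin{example}
Let $G=\C^\times$, let $V$ have weight one, and let $L$ be an unknot with framing $2$. Then $\kappa_{(1,1)}=q^4(q^4-1)$ and $\kappa_{(2,2)}=q^{16}(q^{16}-1)$. The latter has only a simple zero at $q=\sqrt{-1}$, where $\{2\}^2$ has a double zero. The multiple cover term supplies the missing factor:
\[
B_{(2,2)}=\kappa_{(2,2)}-2\Psi_2\kappa_{(1,1)}=q^8(q^8-1)^2(q^8+2).
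\]
\end{example}

\section{Preliminaries: quantum groups and Kauffman skein theory}\label{sec:prelim}

\subsection{Quantum invariants in the solid torus}\label{sec:qg}
Let $G$ be a connected reductive group with weight lattice $X$. Fix a Weyl-invariant symmetric form $(\cdot,\cdot):X\times X\to\Z$ for which every root has positive even norm. We use the following facts about Lusztig's divided power form of the quantum group \cite[Chapters 24, 31 and 32]{Lu}.

Over a commutative $\Z[q^{\pm1}]$-algebra, the integrable $X$-graded modules which are free of finite rank form a ribbon category. It contains the Weyl modules, which have the classical characters. The braiding is the flip composed with an element $R$ of the completed tensor square of the divided power form. We have $R=D+R'$, where $D$ acts on weights $\omega\otimes\omega'$ by $q^{(\omega,\omega')}$, and each term of $R'$ raises the first weight and lowers the second by the same non-zero amount. The pivotal element $K$ acts by $q^{(2\rho,\omega)}$. At $q=\zeta\in\C^\times$, the simple modules are classified by their dominant highest weights and have Weyl-invariant characters.

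A framed oriented link in $\bA\times I$, coloured by Weyl modules, has an invariant
\[
J\in R(G)[q^{\pm1}]\subseteq\Z[q^{\pm1}][X].
\]
To define it, cut the annulus along a radius and take the Reshetikhin--Turaev operator of the resulting tangle. Then compose with the operator $\mathsf g$ that multiplies weight $\omega$ by the formal exponential $\mathsf e^\omega$, and take the trace. We extend $J$ multilinearly to colours in $R(G)$. It is multiplicative in the sense of Section~\ref{sec:concept}, and for a link in a ball it is the usual quantum invariant. We set $\Psi_e\mathsf e^\omega=\mathsf e^{e\omega}$.

As in \cite[Chapter 4]{Oh}, $J$ is given by a {\em state sum}. Take a blackboard framed diagram whose crossings point upwards. Place $R$ at positive crossings, $R_{21}^{-1}$ at negative crossings, $K^{\pm1}$ at the appropriate extrema, and $\mathsf g^{\pm1}$ at the cut. Multiply along each component and take the trace in its colour.

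\subsection{Kauffman skein theory}\label{sec:kauffman}
Let $\K$ be a field containing $\Q(q,t)$. For an oriented three-manifold $Y$, the skein module $\Sk(Y)$ is the $\K$-span of unoriented framed links modulo the relations
\[
L_+-L_-=z(L_0-L_\infty),\qquad\text{positive kink}=t,\qquad\bigcirc=1+\frac{t-t^{-1}}{z}.
\]
Evaluation in $\Sk(S^3)=\K$ is the Kauffman polynomial. From here on, $\chi$ is the indicator function of the odd integers. We quote five facts.

\smallskip\noindent{\bf (K1) Simple objects} \cite{We,BB}.
The idempotent completion of the category of tangles modulo these relations is split semisimple. Its simple objects $V_\lambda$ are indexed by partitions, and $V=V_{(1)}$ is a single strand. Only $|\lambda|\leq k$ occur in $V^{\otimes k}$. The part with $|\lambda|=k$ is killed by all caps. It equals $\bigoplus V_\lambda\otimes S^\lambda$, where the $S^\lambda$ are the simple modules of the Hecke algebra $H_k$, with relation $(T_i-q)(T_i+q^{-1})=0$. The twist on $V_\lambda$ is $\theta_\lambda=t^{|\lambda|}q^{2\operatorname{ct}(\lambda)}$, where $\operatorname{ct}(\lambda)$ is the sum of the contents. Each $V_\lambda$ is symmetrically self-dual, so the braiding acts on the unit summand of $V_\lambda\otimes V_\lambda$ by $\theta_\lambda^{-1}$.

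\smallskip\noindent{\bf (K2) The annulus} \cite{We,BB,KT}.
The algebra $\Sk(\bA\times I)$ is the algebra of symmetric functions over $\K$. The core coloured by $V_\lambda$ is the universal orthogonal character $o_\lambda$. The zero-framed unknot coloured by $p_k$ has value $1+(t^k-t^{-k})/\{k\}$. Put
\[
P_k=p_k-1+\chi(k),\qquad\sigma_{k,i}=(-1)^i\,o_{(k-i,1^i)}\quad(0\leq i<k).
\]
Specialise Littlewood's identity $\sum o_\lambda s_\lambda(y)=\prod_{i\leq j}(1-y_iy_j)\sum s_\lambda s_\lambda(y)$ at $p_k(y)=u^k(s^k-s^{-k})$. Only hooks survive on the left, and the product becomes $(1-s^2u^2)/(1-u^2)$. This gives
\begin{equation}\label{eq:hooks}
1+(s-s^{-1})\sum_{k,i}s^{k-1-2i}\sigma_{k,i}\,u^k
=\Big(1-\frac{(s-s^{-1})^2u^2}{(1-u^2)^2}\Big)^{1/2}\exp\Big(\sum_k\frac{s^k-s^{-k}}{k}P_k\,u^k\Big).
\end{equation}
Letting $s\to1$ gives $P_k=\sum_i\sigma_{k,i}$.

\smallskip\noindent{\bf (K3) Cutting} \cite{Wa,GJS}.
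Cut a manifold along a properly embedded disc. Its skein module is the direct sum, over $\lambda$, of the skein modules of the cut manifold with one point coloured $V_\lambda$ on each copy of the disc. The components of a skein are its partial traces over the multiplicity spaces.

\smallskip\noindent{\bf (K4) Cabling} \cite{RJ,CC}.
Let $C_j$ be the torus curve in $\bA\times I$ which runs $j$ times along the core and once around it, framed by the torus. The Rosso--Jones formula says that $C_j$ coloured by $P_d$ is $\theta^{1/j}\psi^jP_d$. Explicitly, it is
\begin{equation}\label{eq:cable}
t^d\sum_{i=0}^{dj-1}q^{d(dj-1-2i)}\sigma_{dj,i}+\chi(d)(1-\chi(j)).
\end{equation}

\smallskip\noindent{\bf (K5) The strand relation} \cite{MPS,Po}.
Consider skeins in the annulus with one endpoint on each boundary circle, multiplied by nesting annuli. Let $a$ and $a^{-1}$ be the two arcs which wind once. Changing the crossing between a radial strand and the core coloured by $P_k$ changes the skein by
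\begin{equation}\label{eq:strand}
\{k\}(a^k-a^{-k}).
\end{equation}
The direction of $a$ is fixed so that $k=1$ is the defining skein relation. The power sums in \cite{MPS,Po} differ from ours by constants, which do not affect this relation.

\section{Integrality for reductive groups}\label{sec:reductive}

Fix $G$ as in Section~\ref{sec:qg} and a root of unity $\zeta$, allowing $d=1$. Put
\[
X_\zeta=\{\lambda\in X:\zeta^{2(\lambda,\omega)}=1\text{ for all }\omega\in X\}.
\]

\subsection{Transparent colours}
The first lemma is part of the theory of the quantum Frobenius map; see \cite{Ne}. We need it at roots of unity of every order, so we include a short proof, which uses a cyclic vector as in \cite{JL}.

\begin{lem}\label{lem:transparent}
At $q=\zeta$, let $S$ be a simple module with highest weight $\lambda\in X_\zeta$. Then all weights of $S$ lie in $X_\zeta$. For every module $S'$ we have $R=D=D^{-1}$ on $S\otimes S'$ and on $S'\otimes S$.
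\end{lem}

\begin{proof}
Let $v\in S$ be a highest weight vector and $v^*\in S^*$ the dual lowest weight vector. Applying lowering operators shows that the submodule generated by $v^*\otimes v$ contains $v^*\otimes S$. Applying raising operators then shows that it is all of $S^*\otimes S$.

The endomorphism $R_{21}R-1$ of $S\otimes S'$ corresponds by duality to a module map $S^*\otimes S\to S'\otimes S'^*$. For $v'\in S'$ of weight $\omega$, triangularity gives
\[
(v^*\otimes1)(R_{21}R-1)(v\otimes v')=(\zeta^{2(\lambda,\omega)}-1)v'=0 .
\]
So this module map kills the generator, and $R=R_{21}^{-1}$ on $S\otimes S'$. Now $R-D$ raises the weight in $S$, while $R_{21}^{-1}-D^{-1}$ lowers it. Hence both vanish, and $D=D^{-1}$. Every element of $X$ is a weight of some $S'$, so the weights of $S$ lie in $X_\zeta$.
\end{proof}

Fix the link with $l$ components that defines $\kappa_\bk$, and write its colours as $\psi^{k_i}V_i$. Call component $i$ {\em transparent} if $d\mid k_i$. Each colour is an integer combination of Weyl modules. Let $\Delta$ be the direct sum of all Weyl modules that occur, taken over $\C[[h]]$.

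Let $A\subseteq\End(\Delta)$ be the algebra generated by the divided powers and the weight projections. Each colour defines a trace $\tr_i:A\to\C[[h]]$. Let $\cI\subseteq A$ be the annihilator of those composition factors of $\Delta/h\Delta$ whose highest weights lie in $X_\zeta$. It is a two-sided ideal containing $hA$. Call an element of $A\otimes A$ {\em small} if it lies in both $\cI\otimes A$ and $A\otimes\cI$.

\begin{lem}\label{lem:small}
\leavevmode
\begin{enumerate}
\item The elements $R-D$, $R_{21}^{-1}-D^{-1}$ and $R-R_{21}^{-1}$ are small.
\item If component $i$ is transparent, then $\tr_i(\cI)\subseteq h\C[[h]]$.
\item Modify the state sum by placing arbitrary elements of $A\otimes A$ at the crossings. Suppose that $m$ transparent components can be assigned $m$ distinct crossings, each lying on its component and carrying a small element. Then the state sum is divisible by $h^m$.
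\end{enumerate}
\end{lem}

\begin{proof}
For (1), apply Lemma~\ref{lem:transparent} with $S'=A/hA$. The algebra $(A/\cI)\otimes A$ acts faithfully on the sum of the modules $S\otimes(A/hA)$, so the three elements vanish in it. The same holds with the factors exchanged.

For (2), the character of $\psi^{k_i}V_i$ is Weyl-invariant and supported on $k_iX\subseteq X_\zeta$. By Lemma~\ref{lem:transparent} and induction on highest weights, it is an integer combination of characters of simple modules with highest weights in $X_\zeta$. Modulo $h$ the trace is additive over composition factors, so it is the same combination of traces in these simple modules. Hence it kills $\cI$.

For (3), expand each assigned element so that its factor on the corresponding component lies in $\cI$. The product along that component then lies in $\cI[X]$, and (2) gives a factor of $h$.
\end{proof}

\subsection{Reduction to the maximal torus}
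A double point stands for a positive crossing minus a negative one. In the state sum it carries the small element $R-R_{21}^{-1}$. Lifting the first group $l-1$ times gives
\begin{equation}\label{eq:trees}
\kappa_\bk=\sum_T n_T\,J(T).
\end{equation}
Here each $T$ is a singular link whose $l-1$ double points form a spanning tree on the set of components. Neither the diagrams $T$ nor the integers $n_T$ depend on the colours. No self-crossing has been changed, so the framings are those of the original components.

\begin{prop}\label{prop:torus}
If $r<l$, then $J(T)\equiv0\pmod{h^r}$. If $r=l$ and the framings are even, then
\begin{equation}\label{eq:leading}
J(T)\equiv\sum_{\omega_1,\dots,\omega_l}\ \prod_{i=1}^l\big(\zeta^{u_i(2\rho,\omega_i)}\mathsf e^{w_i\omega_i}\big)^{k_i}\prod_{ij\in T}2h\,k_ik_j(\omega_i,\omega_j)\pmod{h^l}.
\end{equation}
Here $\omega_i$ runs over the weights of $V_i$ with multiplicity, and $u_i$ and $w_i$ are the total exponents of $K$ and $\mathsf g$ on component $i$.
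\end{prop}

\begin{proof}
A choice of root assigns to every other component the double point joining it to its parent. If $r<l$, choose a root which is not transparent and apply Lemma~\ref{lem:small}(3).

Let $r=l$. Given an ordinary crossing, choose as root a component passing through it, and assign that crossing to the root. By Lemma~\ref{lem:small}, replacing $R$ by $D$, or $R_{21}^{-1}$ by $D^{-1}$, at this crossing changes the state sum by a multiple of $h^l$. Make these replacements at all ordinary crossings, one at a time.

Only the double points can now move weight between components. A trace vanishes on operators of non-zero weight. Working inwards from the leaves of the tree, we see that only the weight-preserving part $D-D^{-1}=D^{-1}(D^2-1)$ of each double point contributes. All remaining operators are diagonal, so $\tr_i$ is a sum over the weights $k_i\omega_i$.

The factor $D^2-1$ at the edge $ij$ is $2hk_ik_j(\omega_i,\omega_j)+O(h^2)$. It remains to evaluate the other factors at $h=0$. Any two components cross an even number of times, and each component has even writhe. Since $D^2=1$ at $h=0$, the factors $D^{\pm1}$ multiply to $1$. The factors $K$ and $\mathsf g$ give the first product in \eqref{eq:leading}.
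\end{proof}

\begin{thm}\label{thm:reductive}
Let $L$ be an oriented link in $\bA\times I$ with even framings, and let $V_1,\dots,V_n$ be representations of $G$. Then the Schur coefficients of $z\hat f$ lie in $R(G)[q^{\pm1}]$. If $L$ lies in a ball, they lie in $\Z[q^{\pm1}]$.
\end{thm}

\begin{proof}
We verify the hypotheses of Lemma~\ref{lem:criterion} with the constant function $1$. Hypothesis (a) follows from \eqref{eq:trees} and Proposition~\ref{prop:torus}.

For (b), write \eqref{eq:leading} for $\bk/d$ at the root of unity $\zeta^d$, and apply $\Psi_d$. The first product becomes the first product for $\bk$ at $\zeta$. In the second, $h$ is replaced by $dh$ and $k_ik_j$ by $k_ik_j/d^2$. There are $l-1$ edges, so multiplication by $d^{l-1}$ recovers \eqref{eq:leading}. Thus $\hat f$ has no poles at roots of unity other than $\pm1$. At $q=\pm1$, formula \eqref{eq:leading} shows that every term of $B_\bk$ vanishes to order at least $l-1$. Therefore $z\hat f$ is regular there too.

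It remains to check the coefficients. The series $Z$ has integer coefficients and constant term $1$. It is therefore a product of integer powers of factors $1-m$, with $m$ a monomial in $q$, the $\mathsf e^\omega$ and the letters of the alphabets. So $f$ has integer coefficients. By the hook formula for principal specialisations, the substitution $p_k\mapsto p_k/\{k\}$ acts on Schur functions by a matrix with entries in $\Z[q^{\pm1}][\{1\}^{-1},\{2\}^{-1},\dots]$. An element of this ring without poles at roots of unity lies in $\Z[q^{\pm1}]$, since the denominators are monic. Weyl invariance is preserved throughout. For a link in a ball, only $\mathsf e^0$ occurs.
\end{proof}

\section{The orthogonal LMOV conjecture}\label{sec:orthogonal}

We now use the Kauffman polynomial, with $t$ a free variable. Specialising $t$ to powers of $q$ loses information about the poles, so a separate argument is needed.

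Fix $\zeta$ with $d>1$. Let $\cO=\C(t)[[h]]$, and let $\K$ be its field of fractions. Put
\[
\varepsilon=\{d\},\qquad\eta=(-1)^{d-1}=\zeta^{d(d-1)},\qquad[k]=\{k\}/z .
\]
Then $\varepsilon$ generates the maximal ideal of $\cO$, and $\{k\}$ is a unit when $d\nmid k$. A skein is {\em integral} if it is an $\cO$-linear combination of links or tangles. Let $\cS\subseteq\Sk(Y)$ denote the integral skeins. For $Y=S^3$ we have $\cS=\cO$.

\subsection{Integral colours}
Put $\xi_k=\{k\}P_k$. For a link $L$, let $F_k(L)$ be $L$ with every component coloured by $\xi_k$. Define
\[
y_j^{(k)}=t^{-k}\big(F_k(C_j)-\chi(k)(1-\chi(j))\{k\}\big),
\]
and let $N_m\in\Z[y_1,\dots,y_m]$ be given by $\sum_mN_mu^m/m=\log(1+\sum_jy_ju^j)$.

\begin{lem}\label{lem:cables}
\leavevmode
\begin{enumerate}
\item We have $\xi_m\in N_m(y^{(1)})+z^2\Z[z]$. In particular, $\xi_m$ is a $\Z[z,t^{\pm1}]$-linear combination of skeins $F_1(S)$, where each link $S$ meets a meridian disc at most $m$ times.
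\item We have $\xi_{dm}\equiv\eta^mN_m(y^{(d)})\pmod{h^2\cS}$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{eq:cable}, $y_j^{(k)}$ is the coefficient of $u^{kj}$ in \eqref{eq:hooks} at $s=q^k$. For (1), take $s=q$ and apply $u\partial_u\log$. The square root contributes an element of $z^2\Z[z][[u]]$, since its argument is a series in $u^2$.

For (2), take $s=q^d$. The square root is $1$ modulo $h^2$. If $d\nmid k$, then the term $\{dk\}P_k/k$ of the exponent lies in $h\cS$, by (1). A monomial of degree $dj$ which contains one such term contains at least two, so these terms can be dropped modulo $h^2$. For $k=dm$ we have
\[
\frac{\{d^2m\}}{\{dm\}}=\sum_{i=0}^{d-1}q^{dm(d-1-2i)}\equiv d\eta^m\pmod{h^2}.
\]
Hence $1+\sum_jy_j^{(d)}u^j\equiv\exp(\sum_m\eta^m\xi_{dm}u^m/m)$ modulo $h^2\cS$.
\end{proof}

Let $\pi\in\End(V^{\otimes d})$ be the projection onto $U=\bigoplus_{|\lambda|=d}V_\lambda\otimes S^\lambda$. We identify $\End(U)$ with $H_d$. Abbreviate $\sigma_{d,i}$ to $\sigma_i$.

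\begin{lem}\label{lem:hookblock}
The projection $\pi$ is integral. Moreover,
\[
\sigma_i=P_d/d+n_i,\qquad\sum_in_i=0,
\]
where each $n_i$ is the closure of an integral endomorphism of $V^{\otimes d}$.
\end{lem}

\begin{proof}
If $|\lambda|=d$ and $|\lambda'|<d$, then $\theta_\lambda-\theta_{\lambda'}$ is a unit of $\cO$. By the Chinese remainder theorem, $\pi$ is a polynomial over $\cO$ in the twist of $V^{\otimes d}$.

For $0\leq i\leq d-2$, take the product in $H_d$ of the symmetriser on the first $d-1-i$ strands and the antisymmetriser on the last $i+1$. Its denominators are quantum integers smaller than $d$, so it is integral. By the Pieri rule its closure is $\pm(\sigma_i-\sigma_{i+1})$. Finally, $\sigma_i-P_d/d=\frac1d\sum_j(\sigma_i-\sigma_j)$.
\end{proof}

Let $\wp\in H_d$ be the alternating sum of primitive idempotents for the hooks, so that its closure is $P_d$. We need a form of the strand relation which survives the insertion of other operators on the coloured strand.

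\begin{lem}\label{lem:coupon}
Let $M\in\End(U\otimes V)$ be the double braiding. There is an integral $Q\in\End(U\otimes V)$ such that $(\wp\otimes1)(M-1)-\varepsilon Q$ is a sum of commutators $[g\otimes1,\varphi]$, with $g\in H_d$ and $\varphi\in\End(U\otimes V)$.
\end{lem}

\begin{proof}
By (K3), the relation (K5) with $k=d$ is an identity in $\bigoplus_\lambda\End(V_\lambda\otimes V)$. One side is the class of $(\wp\otimes1)(M-1)$. The arcs $a^{\pm d}$ meet the meridian disc $d$ times, so the other side is the class of $\varepsilon Q'$ for an integral $Q'\in\End(V^{\otimes d}\otimes V)$. The summands with $|\lambda|=d$ form the quotient of $\End(U\otimes V)$ by the stated commutators. Take $Q=(\pi\otimes1)Q'(\pi\otimes1)$.
\end{proof}

\subsection{Crossings between two components}
Let $\bH$ be the genus two handlebody in which a two-strand tangle is closed, each strand through its own handle. Cutting both handles gives
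\begin{equation}\label{eq:genus2}
\Sk(\bH)=\bigoplus_{\lambda,\lambda'}\End(V_\lambda\otimes V_{\lambda'}).
\end{equation}
Let $\cL$ be the $\cO$-span of the links which meet each of the two cutting discs at most $d$ times.

Write $\beta$ for the positive crossing and $E$ for the cap-cup tangle. For a two-strand tangle $\tau$, let $\Phi(\tau)$ be its closure with all components coloured by $P_d$. The closures of $\beta^2,1,\beta,\beta E$ are the four links $L_+,L_-,L_0,L_\infty$ at a crossing of two components. The closures of $\beta,\beta^{-1},1,E$ are the four links at a self-crossing.

\begin{prop}\label{prop:mixed}
$\Phi(\beta^2)-\Phi(1)\equiv\eta\,d\,\varepsilon\,\big(\Phi(\beta)-\Phi(\beta E)\big)\pmod{h^2\cL}$.
\end{prop}

\begin{proof}
View $\bH$ as a thickened annulus around the second component, with a handle attached along the first. Replace the first component by $d$ strands carrying $\wp$, which cross the annulus at different heights. Let $a_i$ be the tangle in which strand $i$ winds once around the annulus at its own height.

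The $a_i$ commute with each other. With a suitable numbering they satisfy the affine braid relation $a_{i+1}=T_ia_iT_i$, where $T_i$ is the crossing of strands $i$ and $i+1$. The product $\mathbf a=a_1\cdots a_d$ is the $d$-cable of $a$. Put $b_k=\sum_i(a_i^k-a_i^{-k})$, and write $\langle\cdot\rangle$ for closure through the handle.

By \eqref{eq:strand}, moving a core coloured by $P_k$ through all $d$ strands changes the skein by $\{k\}b_k$. In particular, $b_k$ commutes with $\End(V^{\otimes d})$. We also have
\begin{equation}\label{eq:closures}
\Phi(\beta^2)-\Phi(1)=\varepsilon\langle\wp b_d\rangle,\qquad
\Phi(\beta)=\langle\wp\mathbf a\rangle,\qquad
\Phi(\beta E)=\langle\wp\mathbf a^{-1}\rangle .
\end{equation}
Take the coefficient of $u^d$ in the identity
\[
\prod_i(1-ua_i)=\exp\Big(-\sum_kb_ku^k/k\Big)\prod_i(1-ua_i^{-1}).
\]
It shows that $b_d-\eta d(\mathbf a-\mathbf a^{-1})$ is a rational linear combination of products $b_k\Gamma$, where
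\[
1\leq k<d,\qquad\Gamma=b_{j_1}\cdots b_{j_m}\,e_j(a_1^{-1},\dots,a_d^{-1}),\qquad j_1+\dots+j_m+j=d-k .
\]
Here $e_j$ is an elementary symmetric polynomial. By \eqref{eq:closures}, it suffices to prove $\langle\wp b_k\Gamma\rangle\in h\cL$.

We first show that $\pi\Gamma\pi$ commutes with $H_d$. The elements $T_i$ and $E_i$ commute with $a_ia_{i+1}$ and with the other $a$'s. The skein relation gives
\[
[T_i,\,a_i^{-1}+a_{i+1}^{-1}]=z(a_i^{-1}E_i-E_ia_i^{-1}).
\]
The polynomial $e_j$ is a combination of $1$, $a_i^{-1}+a_{i+1}^{-1}$ and $(a_ia_{i+1})^{-1}$ with coefficients in the other $a$'s. Since $\pi E_i=E_i\pi=0$, it follows that $\pi[T_i,e_j]\pi=0$. The factors $b_{j_1},\dots,b_{j_m}$ commute with $\pi$ and $T_i$, which proves the claim.

As $k<d$, the element $\{k\}$ is a unit. By Lemma~\ref{lem:cables}(1), $P_k$ is an $\cO$-combination of links with at most $k$ strands. Move these links through the $d$-cable one strand at a time. This writes $\langle\wp b_k\Gamma\rangle=\langle\wp b_k\,\pi\Gamma\pi\rangle$ as an $\cO$-combination of skeins, each containing $(\wp\otimes1)(M-1)$ in a ball and integral outside it.

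Outside the ball, the $d$-cable carries only $\pi\Gamma\pi$ and crossings with other strands. So an element of $H_d$ slides along it from the top of the ball to the bottom, and the commutators in Lemma~\ref{lem:coupon} contribute zero. We may therefore fill the ball with $\varepsilon Q$. The resulting links meet the first disc $d$ times and the second at most $k+(d-k)$ times. Hence $\langle\wp b_k\Gamma\rangle\in h\cL$.
\end{proof}

\subsection{Self-crossings}
For single strands, the self-crossing relation is obtained from the previous one by composing with $\beta^{-1}$. This operation does not descend to closures, because it exchanges the two handles. The Casimir element of $H_d$ corrects it.

The bases $T_w$ and $T_{w^{-1}}$ are dual for the standard trace on $H_d$. By the Schur relations \cite[Chapters 7 and 10]{GP}, the element $\Omega=\sum_wT_w\otimes T_{w^{-1}}$ acts on $S^\lambda\otimes S^{\lambda'}$ as zero if $\lambda\neq\lambda'$. If $\lambda=\lambda'$, it acts as $c_\lambda$ times the flip, where
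\[
c_\lambda=q^{\operatorname{ct}(\lambda)}\prod_{\square\in\lambda}[\operatorname{hook}(\square)].
\]

\begin{lem}\label{lem:W}
Let $W$ act on \eqref{eq:genus2} as composition with $c_\lambda\beta_{V_\lambda,V_\lambda}^{-1}$ on the summands with $\lambda=\lambda'$ and $|\lambda|=d$, and as zero on all others. Then $W\cL\subseteq\cL$.
\end{lem}

\begin{proof}
A link which meets one of the discs fewer than $d$ times is killed by $W$. Any other generator of $\cL$ is the closure of a tangle $\tau\in\End(V^{\otimes d}\otimes V^{\otimes d})$. In $\Omega\beta_{U,U}^{-1}$ the two flips of multiplicity spaces cancel. So $W$ sends the closure of $\tau$ to that of $\Omega\beta_{U,U}^{-1}(\pi\otimes\pi)\tau$, which is integral by Lemma~\ref{lem:hookblock}.
\end{proof}

\begin{prop}\label{prop:self}
$\Phi(\beta)-\Phi(\beta^{-1})\equiv\eta\,\varepsilon\,\big(\Phi(1)-\chi(d)\Phi(E)\big)\pmod{h\cL}$.
\end{prop}

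\begin{proof}
Let $c_i=c_\lambda$ for the hook $\lambda=(d-i,1^i)$, and let $\tau_i$ be the closure of $\tau$ with all components coloured by this hook. By (K1), the inverse braiding takes $(\beta E)_i$ to $E_i$. Applying $W$ to Proposition~\ref{prop:mixed} therefore gives
\begin{equation}\label{eq:afterW}
\sum_ic_i\big(\beta_i-(\beta^{-1})_i\big)\equiv\eta\,d\,\varepsilon\sum_i(-1)^ic_i\,(1_i-E_i)\pmod{h^2\cL}.
\end{equation}
Now $c_i=q^{d(d-1-2i)/2}[d]\,[d-1-i]!\,[i]!$ has a simple zero at $h=0$. Since $[d-j]\equiv-\zeta^d[j]$ modulo $h$,
\[
\frac{c_{i+1}}{c_i}=q^{-d}\frac{[i+1]}{[d-1-i]}\equiv-1\pmod h .
\]
Put $\gamma_i=(-1)^ic_i$, and let $\gamma$ be the mean of the $\gamma_i$. Then $\gamma$ has a simple zero, and $\gamma_i-\gamma\in h^2\cO$.

Substitute $\sigma_i=P_d/d+n_i$, using $\sum n_i=0$ and the integrality of $hP_d$. Modulo multiples of integral colours with at most $d$ strands, we find
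\begin{align*}
\sum_i\gamma_i\sigma_i&\equiv\gamma P_d&&\pmod{h^2},\\
\sum_i\gamma_i\,\sigma_i\otimes\sigma_i&\equiv\frac\gamma d\,P_d\otimes P_d&&\pmod{h},\\
\sum_i(-1)^i\gamma_i\sigma_i&\equiv\frac\gamma d\Big(\sum_{i=0}^{d-1}(-1)^i\Big)P_d=\chi(d)\frac\gamma d\,P_d&&\pmod{h}.
\end{align*}
In the second line, the cross terms are $\frac1dP_d\otimes\sum_i(\gamma_i-\gamma)n_i$ and its flip, which are divisible by $h$.

The three left hand sides are the colours in \eqref{eq:afterW} of the closures of $\beta^{\pm1}$, $1$ and $E$, respectively. Thus \eqref{eq:afterW} is $\gamma$ times the asserted congruence.
\end{proof}

\begin{thm}\label{thm:congruence}
The following hold in the Kauffman skein module of any oriented three-manifold.
\begin{enumerate}
\item At a crossing of two different components,
\[
F_d(L_+)-F_d(L_-)\equiv\eta\,d\,\varepsilon^2\big(F_d(L_0)-F_d(L_\infty)\big)\pmod{h^4\cS}.
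\]
\item At a self-crossing, where $L_0$ is the smoothing with one more component,
\[
F_d(L_+)-F_d(L_-)\equiv\eta\big(F_d(L_0)-\chi(d)\,\varepsilon F_d(L_\infty)\big)\pmod{h^2\cS}.
\]
\item A positive kink multiplies $F_d(L)$ by $\eta t^d$, modulo $h^2\cS$. A split zero-framed unknot multiplies it by $t^d-t^{-d}+\chi(d)\varepsilon$.
\end{enumerate}
\end{thm}

\begin{proof}
A neighbourhood of the crossing and the components through it is a copy of $\bH$, and its handles can be twisted to match the framings. The remaining components carry the integral colour $\xi_d$. So (1) is Proposition~\ref{prop:mixed} multiplied by $\varepsilon^2$, and (2) is Proposition~\ref{prop:self} multiplied by $\varepsilon$.

A kink replaces $P_d$ by $\sum_i\theta_i\sigma_i$, where $\theta_i=t^dq^{d(d-1-2i)}$. The $\theta_i$ are congruent modulo $h$, and their mean is $\eta t^d$ modulo $h^2$. By Lemma~\ref{lem:hookblock}, $\sum_i\theta_i\sigma_i\equiv\eta t^dP_d$ modulo $h\cS$. The value of the unknot is given by (K2).
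\end{proof}

If $d$ is replaced by $1$, all these congruences become exact identities: they are the defining relations, rescaled.

\subsection{Cumulants}
We return to $S^3$. Call a group {\em transparent} if it is an $\cO$-combination of links, possibly empty, whose components are all coloured by elements $\xi_k$ with $d\mid k$.

\begin{lem}\label{lem:peel}
If $L_1,\dots,L_l$ are integral and $m$ of the groups $L_2,\dots,L_l$ are transparent, then $\kappa(L_1,\dots,L_l)\in h^{2m}\cO$.
\end{lem}

\begin{proof}
The case $l=1$ is clear. For $l\geq2$, expand $L_1$ into uncoloured links and lift it. Each crossing change merges it with some $L_j$ into an integral first group. If $L_j$ is transparent, this new group is divisible by $h^2$: by \eqref{eq:strand}, passing a strand through $\xi_k$ produces a factor $\{k\}^2$. Induction on $l$ finishes the proof.
\end{proof}

For an uncoloured link divided into $l$ groups, let $\kappa^{(k)}$ be the cumulant obtained by applying $F_k$ to every group.

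\begin{prop}\label{prop:compare}
We have $\kappa^{(1)}\in z^{2l-2}\Z[z,t^{\pm1}]$. If $d$ is odd, then
\[
\kappa^{(d)}\equiv d^{l-1}\Psi_d\kappa^{(1)}\pmod{h^{2l}}.
\]
If $d$ is even, then $\kappa^{(d)}$ is even in $t$ modulo $h^{2l}$.
\end{prop}

\begin{proof}
Let $l=1$. Any diagram can be changed to a descending one, which represents a framed unlink, and smoothings have fewer crossings. So the relations of Theorem~\ref{thm:congruence} determine $F_d(L)$ modulo $h^2$. Their exact versions show that $F_1(L)\in\Z[z,t^{\pm1}]$. For odd $d$, the values $\Psi_dF_1(L)$ satisfy the same relations as $F_d(L)$ modulo $h^2$, so they agree. For even $d$, every coefficient in the relations is even in $t$.

Let $l\geq2$, and lift the first group. By Lemma~\ref{lem:lift} and Theorem~\ref{thm:congruence}(1), each crossing change contributes, up to sign,
\[
\eta\,d\,\varepsilon^2\big(\kappa^{(d)}(L_0)-\kappa^{(d)}(L_\infty)\big)+h^4\kappa' .
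\]
The cumulants here have $l-1$ groups. The first group of $\kappa'$ is integral and the other $l-2$ are transparent, so $h^4\kappa'\in h^{2l}\cO$ by Lemma~\ref{lem:peel}. The same crossing change contributes exactly $z^2(\kappa^{(1)}(L_0)-\kappa^{(1)}(L_\infty))$ to $\kappa^{(1)}$. Since $\Psi_dz^2=\varepsilon^2$, all three assertions follow by induction.
\end{proof}

The partition function of \cite{CC} is \eqref{eq:Z} for the Kauffman polynomial in the zero framing, with every $V_\alpha=V$. It is written there in terms of characters of the Brauer algebra, which are the coefficients of $p_\nu$ in the basis $o_\lambda$ \cite{Ra}. The reformulated invariant $g_\nu(q,t)$ of \cite{CC} is the coefficient of $p_\nu$ in $f$.

\begin{thm}\label{thm:orthogonal}
For every framed link in $S^3$ and every tuple of partitions $\nu$, with parts $k_1,\dots,k_l$,
\[
\frac{\fz_\nu\,z^2\,\big(g_\nu(q,t)-g_\nu(q,-t)\big)}{2\,\{k_1\}\cdots\{k_l\}}\in\Z[z,t^{\pm1}].
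\]
\end{thm}

\begin{proof}
Write a superscript $-$ for the part odd in $t$. Replacing the colours $p_k$ by $P_k$ changes $\kappa_\bk$ only when $l=1$, and then by a constant. So we may use the colours $P_k$. For even $e$, the image of $\Psi_e$ is even in $t$. Hence
\[
\fz_\nu\,g_\nu^-=B_\bk^-=\sum_{e\mid\bk}\mu(e)\chi(e)e^{l-1}\Psi_e\kappa_{\bk/e}^- .
\]
Let $\tilde\kappa_\bk=\{k_1\}\cdots\{k_l\}\,\kappa_\bk$ be the cumulant with colours $\xi_{k_i}$. By Lemma~\ref{lem:cables}(1) and Proposition~\ref{prop:compare},
\begin{equation}\label{eq:degree}
\tilde\kappa_\bk\in z^{2l-2}\Z[z,t^{\pm1}].
\end{equation}

We check the hypotheses of Lemma~\ref{lem:criterion} for the family $\kappa_\bk^-$. If $r<l$, take as first group a component with $d\nmid k_i$. Lemma~\ref{lem:peel} gives $\tilde\kappa_\bk\in h^{2r}\cO$, which implies (a).

If $r=l$, replace the colours $\xi_{k_i}$ one at a time by the expressions in Lemma~\ref{lem:cables}(2). Both the old and the new groups are transparent. Each error is $h^2$ times a cumulant with one integral group and $l-1$ transparent ones, so it lies in $h^{2l}\cO$ by Lemma~\ref{lem:peel}.

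For odd $d$, the new colours arise from the colours $\xi_{k_i/d}$ of Lemma~\ref{lem:cables}(1) by replacing $F_1$ with $F_d$ and applying $\Psi_d$ to the coefficients. This holds up to constants in $h^2\cO$, which are negligible for the same reason. Proposition~\ref{prop:compare} then gives
\[
\tilde\kappa_\bk\equiv d^{l-1}\Psi_d\tilde\kappa_{\bk/d}\pmod{h^{2l}}.
\]
For even $d$, the coefficients in the new colours are even in $t$, so the same proposition gives $\tilde\kappa_\bk^-\equiv0$ modulo $h^{2l}$. In both cases, dividing by $\{k_1\}\cdots\{k_l\}$ gives (b).

By Lemma~\ref{lem:criterion}, the expression in the theorem has no pole at a root of unity other than $\pm1$. By \eqref{eq:degree}, it has none at $\pm1$. It equals
\[
\frac{z^2\sum_{e\mid\bk}\mu(e)\chi(e)e^{l-1}\Psi_e\tilde\kappa_{\bk/e}^-}{\{k_1\}^2\cdots\{k_l\}^2}.
\]
The numerator lies in $\Z[z,t^{\pm1}]$, because $\{e\}\in\Z[z]$ for odd $e$. The denominator is a monic polynomial in $\Z[z]$. As the quotient has no poles, it lies in $\Z[z,t^{\pm1}]$.
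\end{proof}

\section{Glossary of notation}

{\small
\begin{multicols}{2}
\raggedright
\begin{list}{}{\renewcommand{\makelabel}[1]{#1\hfil}}
\item[$A,\cI$] operator algebra and its ideal \hfill Sec.~\ref{sec:reductive}
\item[$\bA$] the annulus \hfill Sec.~\ref{sec:concept}
\item[$B_\bk$] M\"obius sum of cumulants \hfill Eq.~\eqref{eq:fhat}
\item[$\beta,E$] crossing and cap-cup \hfill Sec.~\ref{sec:orthogonal}
\item[$C_j$] the $(j,1)$ torus curve \hfill Sec.~\ref{sec:kauffman}
\item[$\chi$] indicator of odd integers \hfill Sec.~\ref{sec:kauffman}
\item[$D$] diagonal part of $R$ \hfill Sec.~\ref{sec:qg}
\item[$d,h,r$] local data at $\zeta$ \hfill Sec.~\ref{sec:concept}
\item[$\varepsilon,\eta$] $\{d\}$ and $(-1)^{d-1}$ \hfill Sec.~\ref{sec:orthogonal}
\item[$F_k$] colouring by $\xi_k=\{k\}P_k$ \hfill Sec.~\ref{sec:orthogonal}
\item[$\Phi$] closure coloured by $P_d$ \hfill Sec.~\ref{sec:orthogonal}
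\item[$\kappa$] cumulant \hfill Sec.~\ref{sec:concept}
\item[$\cL$] lattice in $\Sk(\bH)$ \hfill Sec.~\ref{sec:orthogonal}
\item[$P_k$] shifted power sum \hfill Sec.~\ref{sec:kauffman}
\item[$\cS$] integral skeins \hfill Sec.~\ref{sec:orthogonal}
\item[$\sigma_{k,i}$] signed hook character \hfill Sec.~\ref{sec:kauffman}
\item[$W$] corrected inverse braiding \hfill Lem.~\ref{lem:W}
\item[$X,X_\zeta$] weight lattices \hfill Sec.~\ref{sec:reductive}
\end{list}
\end{multicols}}

\end{document}
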